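# The modular Hamiltonian of a double cone for massive free fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We diagonalize the vacuum modular operator of a double cone for the free Dirac, Majorana and Klein–Gordon fields, for every mass $m>0$ and every space dimension $d\ge1$. In each partial wave the modular Hamiltonian becomes multiplication by a real variable under an explicit unitary integral transform. The kernel is a scattering solution of a radial equation, evaluated at the radius of the double cone. The potential in that equation is built from the unique solution of a Painlevé V equation that stays in $(-1,1)$ on the whole half-line. We prove normalization and completeness, and we also obtain the modular conjugation.

## 1. Introduction

La Piana and Morsella [1], building on Hislop [2], treated the massless Dirac and Majorana fields in $3+1$ dimensions. They showed that the modular group of the unit double cone acts on Cauchy data with generator

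$$\Psi\longmapsto-\pi\big[(1-|\mathbf x|^2)\partial_k-x_k\big]\gamma^0\gamma^k\Psi .\tag{1}$$

The scalar analogue is in [3, 4]. These results rest on conformal symmetry, and [1] names the massive case as an open problem.

**Previous results for $m>0$.** The best results known to me are the following.

* For balls in higher dimensions there are abstract operator formulas [5], numerical approximations [6], and operator bounds [7]. Hollands, Longo and Morsella [7] record that an explicit description is known only for $m=0$.
* For fermions in $1+1$ dimensions there are small-mass expansions [8, 9] and numerical approximations [10].
* In $1+1$ dimensions, Painlevé V governs the entropies of an interval [11]. It also enters the differential equations for the modular eigenvectors [12].
* Arias and Fondevila [13] recently obtained the modular Hamiltonian of the **scalar field in $1+1$ dimensions** for every mass. Their eigenvectors come from a linear integral equation and are normalized by a Painlevé V transcendent. They outline a proof of completeness and defer the details. They list the Dirac field and the modular conjugation as expected extensions.

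**What is new.** Theorem 2 gives the modular operator and the modular conjugation for the massive Dirac and Majorana fields in every dimension. In particular it solves the $(3+1)$-dimensional problem posed in [1]. The same proof covers the massive scalar field in every dimension. The answer is a spectral resolution in terms of Painlevé functions. We do not claim an elementary position-space kernel.

**Method and credit.** In each partial wave the local subspace is a de Branges space of entire functions of the energy [14]. Modular eigenvectors are entire functions orthogonal to this space for a sign-changing Jacobi-type weight. We construct them from a scalar form of the Lax pair of Painlevé V [15]. Our use of Cauchy transforms and Christoffel–Darboux kernels is modelled on the theory of orthogonal polynomials [16, 17].

## 2. Statement of the result

By scaling we set $m=1$. Thus $R>0$ stands for the mass times the radius of the ball $B_R\subset\mathbb R^d$ at the base of the double cone.

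### 2.1 The fields

Each field has a complex Hilbert space $\mathcal K$ of classical solutions, a Hamiltonian $h$, and a local subspace $\mathcal K_R$. We work in momentum space.

* **Dirac and Majorana.** Here $\mathcal K=L^2(\mathbb R^d;\mathbb S)$ and $h=\alpha\cdot\mathbf p+\beta$, where $\alpha_1,\dots,\alpha_d,\beta$ are anticommuting Hermitian involutions of the spinor space $\mathbb S$. The space $\mathcal K_R$ is the closure of $\{\hat g:g\in C_c^\infty(B_R;\mathbb S)\}$.
* **Klein–Gordon.** Here $\mathcal K$ is $L^2$ of the two-sheeted hyperboloid $p_0^2=\mathbf p^2+1$ with measure $d\mathbf p/(2|p_0|)$, and $h=p_0$. The space $\mathcal K_R$ is the closure of $\{\hat g_1+p_0\hat g_2:g_j\in C_c^\infty(B_R)\}$.

Let $P_\pm$ be the positive and negative spectral projections of $h$.

For the Dirac field, as in [1], the one-particle space is $\mathcal K$ with complex structure $\imath=i(P_+-P_-)$. The local real subspace is $H=\mathcal K_R$.

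The *neutral* fields are the real scalar field and, where it exists, the Majorana field. They have an antiunitary involution $\Gamma$ with $\Gamma h=-h\Gamma$ and $\Gamma\mathcal K_R=\mathcal K_R$. The one-particle space is $P_+\mathcal K$ with $\imath=i$, and $H=\{P_+F:F=\Gamma F\in\mathcal K_R\}$.

The Tomita operator $s=J\Delta^{1/2}$ maps $f+\imath g$ to $f-\imath g$ for $f,g\in H$. The modular operator and conjugation of the double cone field algebra are the second quantizations of $\Delta$ and $J$, with the usual twist of $J$ for fermions [18, 19]. It therefore suffices to find $\Delta$ and $J$.

### 2.2 Partial waves

For the scalar field, choose an orthonormal basis of $L^2(S^{d-1})$ consisting of homogeneous harmonic polynomials $Y(\mathbf p)$.

For spinors we use the standard decomposition into spinor harmonics [20]. There is a family of homogeneous $\mathbb S$-valued polynomials $Y$ with $\alpha\cdot\nabla Y=0$ and $\beta Y=\beta_YY$, $\beta_Y=\pm1$, such that the harmonic polynomials $Y$ and $(\alpha\cdot\mathbf p)Y$ together form an orthonormal basis of $L^2(S^{d-1};\mathbb S)$.

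With $\lambda=\deg Y+d/2-1$, put

$$(a,b)=\begin{cases}(\lambda,\lambda)&\text{scalar},\\(\lambda,\lambda+1)&\text{spinor},\ \beta_Y=1,\\(\lambda+1,\lambda)&\text{spinor},\ \beta_Y=-1.\end{cases}$$

For spinors in $d=3$, $\lambda$ is the total angular momentum. Always $a,b\ge-\frac12$, and $a,b>0$ unless $d\le2$ and $\deg Y=0$. We write

$$a_+=a,\quad a_-=b,\quad c=\tfrac{a+b}2,\quad \Sigma=\{E\in\mathbb R:|E|\ge1\},\quad w(E)=|E-1|^a|E+1|^b .$$

Let $F$ be a function on $\Sigma$. In the spinor case the eigenprojections of the matrix $h(\mathbf p)$ are $\frac12(1+h/E)$ with $E=\pm\sqrt{p^2+1}$, $p=|\mathbf p|$. Also $Y^\dagger(\alpha\cdot\mathbf p)Y=0$. Hence

$$\|F(h)Y\|^2=\int_0^\infty\sum_{E=\pm\sqrt{p^2+1}}|F(E)|^2\,\frac{E+\beta_Y}{2E}\,p^{2\lambda+1}dp=\frac12\int_\Sigma|F|^2w\,dE .$$

The scalar case is the same, with the fraction replaced by $1/(2|E|)$. So the maps $F\mapsto\sqrt2F(h)Y$ identify $\mathcal K$ with $\bigoplus_YL^2(w)$, where $L^2(w)=L^2(\Sigma,w\,dE)$.

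Finally we pass to the rapidity $\theta>0$:

$$F^\pm(\theta)=\big(w(\pm\cosh\theta)\sinh\theta\big)^{1/2}F(\pm\cosh\theta).$$

The map $F\mapsto(F^+,F^-)$ is unitary from $L^2(w)$ onto $L^2(\mathbb R_+)\oplus L^2(\mathbb R_+)$. The two summands correspond to $P_\pm$.

### 2.3 The kernel

Let $a,b>0$ and $\nu\in\mathbb R$. A prime denotes $\partial_r$. Consider the equation

$$\frac{y''+y'/r}{1-y^2}+\frac{y\,y'^2}{(1-y^2)^2}=4\Big(y-\frac\nu r\Big)+\frac1{r^2}\Big(\frac{b^2}{(1-y)^2}-\frac{a^2}{(1+y)^2}\Big).\tag{2}$$

For the unknown $(y+1)/(y-1)$ this is the standard fifth Painlevé equation, with parameters $(b^2/2,\,-a^2/2,\,-8\nu,\,8)$.

**Proposition 1.** *Equation (2) has exactly one solution $y:(0,\infty)\to(-1,1)$. It depends continuously on $\nu$ in $C^2_{\rm loc}$. Put $y_\circ=(a-b)/(a+b)$. Locally uniformly in $\nu$, we have $\sup|y|<1$ and, for some $\varepsilon\in(0,1)$,*

$$|y-y_\circ|+|ry'|=O(r^\varepsilon)\quad(r\to0),\qquad |y-\nu/r|+|y'|=O(r^{-2})\quad(r\to\infty).\tag{3}$$

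With this solution put $V=y-\nu/r$, $A_\pm=r(1\pm y)$, and

$$U(r,E)=1-E^2+2(E-y)V-\frac{y'^2}{4(1-y^2)}+\frac1{2r^2}\Big(\frac{a^2}{1+y}+\frac{b^2}{1-y}-\frac12\Big).\tag{4}$$

By (3), $U=1-E^2+O(r^{-2})$ at infinity. So there are unique functions $u^\pm_\nu(r,\theta)$ with

$$(u_\nu^\pm)''=U(r,\pm\cosh\theta)\,u^\pm_\nu,\qquad u^\pm_\nu=\sin\Big(r\sinh\theta\pm\nu\theta+\frac\pi4-\frac{\pi a_\pm}2\Big)+o(1)\quad(r\to\infty).$$

The kernel is

$$v^\pm_\nu(\theta)=u^\pm_\nu(R,\theta).\tag{5}$$

This covers all partial waves when $d\ge3$.

In the remaining cases $\min(a,b)\le0$. There we form $y$, $A_\pm$ and $u_\nu^\pm$ with the parameters $(a+1,b+1)$, and put

$$v^\pm_\nu(\theta)=\frac{(u^\pm_\nu)'(R,\theta)-L(\pm\cosh\theta)\,u^\pm_\nu(R,\theta)}{\sqrt{1+L_1^2}\;\sinh\theta}.\tag{6}$$

Here $L(E)=L_1E+L_0$ is the affine function with $L(\pm1)=\big(A_\pm'(R)-2(a_\pm+1)\big)/\big(2A_\pm(R)\big)$.

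### 2.4 The main theorem

**Theorem 2.** *Let $d\ge1$ and $R>0$.*

**(i)** *In each partial wave, the maps*

$$(\mathcal V_\pm g)(\theta)=\sqrt{\frac2\pi}\int_{\mathbb R}v^\pm_\nu(\theta)\,g(\nu)\,d\nu,$$

*defined for compactly supported $g\in L^2(\mathbb R)$, extend to unitaries $L^2(\mathbb R)\to L^2(\mathbb R_+)$.*

**(ii)** *Put $g_\pm=\mathcal V_\pm^{-1}F^\pm$. A vector of $\mathcal K$ lies in $\mathcal K_R$ if and only if $g_-=e^{\pi\nu}g_+$ in every partial wave.*

**(iii)** *Let $\Theta(g_+,g_-)=(g_-,g_+)$ in every partial wave. For the Dirac field,*

$$\log\Delta\,(g_+,g_-)=(2\pi\nu\,g_+,\,-2\pi\nu\,g_-),\qquad J=\Theta .$$

*For the Majorana and Klein–Gordon fields,*

$$\log\Delta\;g_+=2\pi\nu\,g_+,\qquad J=\Gamma\Theta|_{P_+\mathcal K}.$$

*The multiplication operators have their maximal domains.*

In particular, the spectrum of $\log\Delta$ is $\mathbb R$ and is purely absolutely continuous. It is simple for each partial wave and each sign of the energy.

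The massive counterpart of (1), the generator $\imath\log\Delta$ on Dirac Cauchy data, is

$$F^\pm(\theta)\longmapsto4i\int_{\mathbb R}d\nu\;\nu\,v^\pm_\nu(\theta)\int_0^\infty d\theta'\,v^\pm_\nu(\theta')\,F^\pm(\theta'),$$

with the integrals taken in the $L^2$ sense.

Throughout the proofs, estimates are locally uniform in $\nu$.

## 3. Proof of Proposition 1

Put $y=\sin\eta$ with $|\eta|<\pi/2$, and $t=\log r$. A dot denotes $d/dt$. Equation (2) becomes

$$\ddot\eta=\cos\eta\;G(r,\sin\eta),\qquad G(r,y)=4r^2y-4\nu r+G_0(y),\qquad G_0(y)=\frac{b^2}{(1-y)^2}-\frac{a^2}{(1+y)^2}.$$

The function $G_0$ has positive derivative, vanishes at $y_\circ$, and tends to $\pm\infty$ as $y\to\pm1$.

**A priori bound.** For $y>0$ we have $4r^2y-4|\nu|r\ge-\nu^2/y$. So there is $y_*=\sin\eta_*\in(|y_\circ|,1)$ such that $\pm G(r,\pm y)>0$ for all $r>0$ and $y\in[y_*,1)$.

Suppose a global solution has $\eta(t_0)>\eta_*$. Follow it from $t_0$ in a direction in which its derivative is nonnegative. It then stays above $\eta_*$ and is strictly convex, so it is unbounded. This is impossible. The same argument applies below $-\eta_*$. Thus every global solution satisfies $|\eta|\le\eta_*$.

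**Existence.** The constants $-\eta_*$ and $\eta_*$ are a subsolution and a supersolution. So the problem on $[-n,n]$ with zero boundary values has a solution between them. These solutions have locally bounded second derivatives. By Arzelà–Ascoli, a subsequence converges to a global solution.

**Behaviour at $0$.** Take any global solution and put $\zeta=\eta-\arcsin y_\circ$. For $t\le0$,

$$\ddot\zeta=q\zeta+O(e^t),\qquad q=\cos\eta\;G_0(\sin\eta)/\zeta,$$

and $q$ lies between two positive constants $q_0$ and $q_1$.

Fix $0<\varepsilon<\min(1,\sqrt{q_0})$. For large $C$ and every $\delta>0$, the maximum principle gives $|\zeta|\le Ce^{\varepsilon t}+\delta e^{-\varepsilon t}$. Hence $\zeta=O(e^{\varepsilon t})$. The equation gives the same bound for $\ddot\zeta$, and interpolation gives it for $\dot\zeta$.

**Behaviour at $\infty$.** For large $r$ put $\zeta=\eta-\arcsin(\nu/r)$. Then

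$$\zeta''+\zeta'/r=q\zeta+O(r^{-2}),\qquad q=4\cos\eta\,(\sin\eta-\nu/r)/\zeta\in[4\cos^2\eta_*,\,4].$$

Comparison with $Cr^{-2}+\delta r$ gives $\zeta=O(r^{-2})$. So $(r\zeta')'=O(r^{-1})$. By the mean value theorem, $\zeta'=O(r^{-2})$ at some point of each interval $[r,r+1]$. Hence $\zeta'=O(r^{-2})$ everywhere. This proves (3) for every global solution.

**Uniqueness.** Put $s_\pm=\sqrt{1\pm y}=\cos\frac\eta2\pm\sin\frac\eta2$. Then $\ddot s_\pm=\pm\frac12s_\mp\ddot\eta-\frac14s_\pm\dot\eta^2$, so

$$\frac{\ddot s_+}{s_+}-\frac{\ddot s_-}{s_-}=G(r,y),\qquad s_+\ddot s_++s_-\ddot s_-=-\frac{\dot\eta^2}2 .\tag{7}$$

We use a Picone-type identity, as in [21]. For two solutions $y$ and $\tilde y$, let

$$\omega_\pm=\frac d{dt}\log\frac{s_\pm}{\tilde s_\pm},\qquad I=\sum_\pm(s_\pm^2-\tilde s_\pm^2)\,\omega_\pm .$$

Differentiating and using (7),

$$\dot I=(y-\tilde y)\big(G(r,y)-G(r,\tilde y)\big)+\sum_\pm(s_\pm^2+\tilde s_\pm^2)\,\omega_\pm^2 .$$

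Since $G$ is strictly increasing in $y$, we have $\dot I\ge0$, with strict inequality where $y\ne\tilde y$. By (3), $I\to0$ as $t\to\pm\infty$. Hence $y=\tilde y$.

Continuity in $\nu$ follows from the a priori bound, Arzelà–Ascoli and uniqueness. ∎

## 4. The linear problem

Define the signed weight

$$w_\nu(E)=\pm e^{\pm\pi\nu}w(E)\qquad(\pm E>1).$$

The next proposition contains everything we shall need about the kernel.

**Proposition 3.** *Let $a,b\ge-\frac12$. For each $\nu$ there are entire functions $\varphi_1,\varphi_2$, real on $\mathbb R$, and holomorphic functions $\psi_1,\psi_2$ on $\mathbb C\setminus\Sigma$, with the following properties.*

**(A)** *We have $|\varphi_j(E)|\le C(1+|E|)^Ce^{R|E|}$. The function $\varphi_1$ is jointly continuous in $(\nu,E)$, and $\varphi_1(1)\neq0$.*

**(B)** *The $\psi_j$ extend continuously to each side of $\Sigma\setminus\{\pm1\}$, and*

$$\psi_j(E+i0)-\psi_j(E-i0)=2i\,w_\nu(E)\varphi_j(E),\qquad \psi_1\varphi_2-\psi_2\varphi_1=1 .$$

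*They are $O(|E|^Ce^{-R|\operatorname{Im}E|})$ at infinity and $o(|E\mp1|^{-1})$ at $\pm1$.*

**(C)** *We have $\varphi_1^\pm=e^{\mp\pi\nu/2}v^\pm_\nu$ and $\varphi_2^\pm=O(e^\theta)$. There are continuous real functions $\delta_\pm$ such that, for $\theta>0$,*

$$v^\pm_\nu(\theta)=\sin\big(R\sinh\theta\pm\nu\theta+\delta_\pm(\nu)\big)+O(e^{-\theta}).$$

**Proof.** In Steps 1–6 we assume $a,b>0$. We write $[f,g]=fg'-f'g$.

**Step 1: the Lax pair.** Put

$$U_\pm=\frac{(\sqrt{A_\pm})''}{\sqrt{A_\pm}}+\frac{a_\pm^2}{A_\pm^2}=\frac1{r^2}\Big(\frac{\ddot s_\pm}{s_\pm}-\frac14+\frac{a_\pm^2}{s_\pm^4}\Big).$$

The first identity in (7) gives $U_+-U_-=4V$. The second shows that $\frac{1+y}2U_++\frac{1-y}2U_-$ equals the sum of the last two terms of (4).

So the affine functions $U-(1-E^2)$ and $\frac{1+E}2U_++\frac{1-E}2U_-$ of $E$ have the same slope and agree at $E=y$. Therefore $U(r,\pm1)=U_\pm$. With $A=r(E+y)$, this reads

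$$A^2U-\tfrac12AA''+\tfrac14A'^2=a_\pm^2\qquad\text{at }E=\pm1.\tag{8}$$

We claim that, for all $E$,

$$(E^2-1)\,\partial_EU=2A'U+AU'-\tfrac12A'''.\tag{9}$$

Both sides are cubic polynomials in $E$ with leading coefficient $-2$. Their $E^2$ coefficients are $2V$ and $4V-2(ry)'+2rV'$, which agree because $rV=ry-\nu$. Both sides vanish at $E=\pm1$, as one sees by differentiating (8) in $r$. This proves (9).

Define

$$\mathcal Lu=(E^2-1)\,\partial_Eu-Au'+\tfrac12A'u .$$

If $u''=Uu$, then $(\partial_r^2-U)\mathcal Lu$ is $u$ times the difference of the two sides of (9). So $\mathcal L$ maps solutions to solutions. If moreover $\mathcal Lu=\mu(E)u$, then

$$(E^2-1)\,\partial_E\binom u{u'}=(M+\mu)\binom u{u'},\qquad M=\begin{pmatrix}-A'/2&A\\AU-A''/2&A'/2\end{pmatrix}.\tag{10}$$

The matrix $M$ is traceless. By (8), $\det M=-a_\pm^2$ at $E=\pm1$.

**Step 2: the regular solution.** Note that $c(1\pm y_\circ)=a_\pm$. By (3), $U=(c^2-\frac14)r^{-2}+\tilde U$ with $\tilde U=O(r^{\varepsilon-2})$ at $0$, locally uniformly in $E$. So the Volterra equation

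$$n(r)=1+\frac1{2c}\int_0^r\big(1-(x/r)^{2c}\big)\,x\,\tilde U(x,E)\,n(x)\,dx$$

can be solved by iteration. It gives a solution $\phi=r^{c+1/2}n$ of $\phi''=U\phi$. This solution is entire in $E$, real for real $E$, and continuous in $\nu$.

As $r\to0$ we have $n\to1$, $rn'\to0$ and $\partial_En\to0$. Hence $r^{-c-1/2}\mathcal L\phi\to-c(E+y_\circ)$. A solution independent of $\phi$ behaves like $r^{1/2-c}$. Therefore

$$\mathcal L\phi=-c(E+y_\circ)\,\phi .\tag{11}$$

**Step 3: the Jost solution.** On $\mathbb C\setminus\Sigma$ let $k=\sqrt{1-E^2}$. All roots, powers and $\arcsin$ are principal branches, so $\operatorname{Re}k>|\operatorname{Im}E|$.

Write $U=k^2+W$ with $W=2EV+Q(r)$. By (3), $V$, $V'$ and $Q$ are $O(r^{-2})$ at infinity. Define a solution $f=e^{-kr}n$, with a new function $n$, by

$$n(r)=1+\int_r^\infty\frac{1-e^{-2k(x-r)}}{2k}\,Wn\,dx,\qquad n'(r)=-\int_r^\infty e^{-2k(x-r)}\,Wn\,dx .\tag{12}$$

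For $r\ge R$ and $E$ bounded away from $\pm1$, we have $|W/k|\le Cr^{-2}$ uniformly. So the iteration converges uniformly there. Thus $f$ is holomorphic in $E$, continuous up to each side of $\Sigma\setminus\{\pm1\}$, and continuous in $\nu$. It satisfies $f(r,\bar E)=\overline{f(r,E)}$ and

$$|f(R,E)|+|E|^{-1}|f'(R,E)|\le Ce^{-R|\operatorname{Im}E|}\qquad(|E|\ge2).\tag{13}$$

For fixed $E\notin\Sigma$ and $r\to\infty$, we have $n\to1$, $rn'\to0$ and $\partial_En\to0$. Also $ry\to\nu$ and $(ry)'\to0$. Hence $e^{kr}\mathcal Lf\to k\nu+E/2$. Every decaying solution is a multiple of $f$, so

$$\mathcal Lf=(k\nu+E/2)\,f.\tag{14}$$

**Step 4: the connection formula.** By (10), (11) and (14),

$$(E^2-1)\,\partial_E[f,\phi]=\big(k\nu+E/2-c(E+y_\circ)\big)[f,\phi].$$

Hence $[f,\phi]=C_\nu D$, where

$$D(E)=k^{1/2}\,e^{-\nu\arcsin E}\,(1-E)^{-a/2}(1+E)^{-b/2}.$$

Evaluation at $E=0$ shows that $C_\nu$ is real and continuous in $\nu$. It is nonzero. Otherwise, for $E>1$, both boundary values of $f$ would be multiples of $\phi$, although they are linearly independent.

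Put $\varphi=\phi/C_\nu$ and $\psi=f/D$. Then

$$[\psi,\varphi]=1,\qquad\mathcal L\psi=c(E+y_\circ)\,\psi.\tag{15}$$

Let $E=\pm\cosh\theta$ and $p=\sinh\theta$, and take boundary values at $E\pm i0$. There $k=-ip$ and

$$D^{-1}=\sqrt{w/p}\;e^{\pm\pi\nu/2}\,e^{i\gamma_\pm},\qquad\gamma_\pm=\pm\nu\theta+\frac\pi4-\frac{\pi a_\pm}2 .$$

Since $f\sim e^{ipr}$, we have $u_\nu^\pm=\operatorname{Im}(e^{i\gamma_\pm}f)$.

Because $\varphi$ is real, (15) gives $[\operatorname{Im}\psi,\varphi]=0$ and $[\operatorname{Re}\psi,\varphi]=1$. So $\operatorname{Im}\psi$ is a multiple of $\varphi$. The factor is $[\operatorname{Re}\psi,\operatorname{Im}\psi]=p|D|^{-2}=e^{\pm\pi\nu}w$. Therefore, for all $r$,

$$\operatorname{Im}\psi(r,E+i0)=w_\nu\,\varphi,\qquad\sqrt{wp}\;\varphi=e^{\mp\pi\nu/2}u^\pm_\nu .\tag{16}$$

Now set $(\varphi_1,\varphi_2,\psi_1,\psi_2)=(\varphi,\varphi',\psi,\psi')|_{r=R}$.

**Step 5: proof of (A) and (B).** By (10) and (11), the vector $X=(E\varphi_1,\varphi_2)^T$ satisfies

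$$\partial_EX=\Big[R\begin{pmatrix}0&1\\-1&0\end{pmatrix}+O(|E|^{-1})\Big]X\qquad(|E|\ge2).$$

Gronwall's inequality along rays gives the bound in (A). At $E=1$, (11) reads

$$A_+\varphi'=(\tfrac12A_+'+a)\,\varphi.\tag{17}$$

Since $\varphi$ and $\varphi'$ cannot vanish together, $\varphi_1(1)\ne0$.

By (10) and (15), $(\psi_1,\psi_2)$ solves a system with simple poles at $E=\pm1$. The residue matrices are $\frac12(a_\pm\pm M)$, with eigenvalues $0$ and $a_\pm>0$. By Frobenius theory, $(\psi_1,\psi_2)$ equals a vector in the kernel of the residue plus $O(|E\mp1|^{\varepsilon'})$, for some $\varepsilon'>0$. In particular it is bounded near $\pm1$. The first row of the residue gives, at $r=R$,

$$A_\pm\psi'-(\tfrac12A_\pm'-a_\pm)\,\psi=O(|E\mp1|^{\varepsilon'}).\tag{18}$$

The rest of (B) follows from (13), (15) and (16).

**Step 6: proof of (C).** Take $E=\pm\cosh\theta$ with $\theta\ge1$, $k=-ip$ and $r\ge R$. Then $W/(2k)=\pm iV+O(p^{-1}r^{-2})$.

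Put $n_0(r)=\exp(\pm i\int_r^\infty V)$, so that $n_0=1\pm i\int_r^\infty Vn_0$. Since $(Vn_0)'$ is integrable, integration by parts gives

$$\int_r^\infty e^{2ip(x-r)}Vn_0\,dx=O(p^{-1}).$$

So $n_0$ satisfies the first equation in (12) up to a uniform error $O(p^{-1})$. By Gronwall's inequality, $n=n_0+O(p^{-1})$. The second equation in (12) then gives $n'=O(1)$.

With $\chi_\pm=Rp+\gamma_\pm\pm\int_R^\infty V$, we obtain

$$u_\nu^\pm(R,\theta)=\sin\chi_\pm+O(e^{-\theta}),\qquad p^{-1}(u_\nu^\pm)'(R,\theta)=\cos\chi_\pm+O(e^{-\theta}).\tag{19}$$

Together with (16), this proves (C) for $\theta\ge1$. For $\theta\le1$ only boundedness is needed. It follows from (A), because $w\sinh\theta$ is bounded there whenever $a,b\ge-\frac12$.

**Step 7: the case $\min(a,b)\le0$.** Construct $\varphi$ and $\psi$ with the parameters $(a+1,b+1)$, whose weight is $(E^2-1)w$. Let $L$ be as in (6), and let $N=\sqrt{1+L_1^2}$. At $r=R$ put

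$$\varphi_1=\frac{\varphi'-L\varphi}N,\qquad\psi_1=\frac{\psi'-L\psi}{N(E^2-1)},\qquad\varphi_2=-N(E^2-1)\varphi,\qquad\psi_2=-N\psi .$$

The jump relations, the determinant identity and the bounds at infinity follow directly from those already proved.

Now use (17) and (18) with the shifted parameters. The first gives $N\varphi_1(1)=2(a+1)\varphi(R,1)/A_+(R)\neq0$. The second gives $\psi_1=O(|E\mp1|^{\varepsilon'-1})$.

By (16), $\varphi_1^\pm=e^{\mp\pi\nu/2}v_\nu^\pm$ with $v_\nu^\pm$ as in (6). By (19), $\varphi_2^\pm=O(e^\theta)$ and

$$v^\pm_\nu=\frac{\cos\chi_\pm\mp L_1\sin\chi_\pm}N+O(e^{-\theta})=\sin\Big(\chi_\pm+\frac\pi2\pm\arctan L_1\Big)+O(e^{-\theta}).\qquad∎$$

## 5. The local subspace

Let $\mathcal D$ be the space of Fourier transforms of functions in $C_c^\infty(-R,R)$. By the Paley–Wiener theorem, it consists of the entire functions that are $O(|E|^{-n}e^{R'|\operatorname{Im}E|})$ for some $R'<R$ and all $n$. Let $\mathcal B$ be the closure of $\mathcal D$ in $L^2(w)$.

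**Lemma 4.** *(a) Under the identification of §2.2, $\mathcal K_R=\bigoplus_Y\mathcal B$.*

*(b) The space $\mathcal B$ consists of the entire functions of exponential type at most $R$ that lie in $L^2(w)$. Point evaluations are continuous on $\mathcal B$.*

**Proof.** (a) Write $F(E)=F_1(E^2-1)+(E-\beta_Y)F_2(E^2-1)$, with $\beta_Y=0$ in the scalar case. Then

$$F(h)Y=F_1(\mathbf p^2)\,Y+F_2(\mathbf p^2)\,(\alpha\cdot\mathbf p)Y,$$

with $p_0$ in place of $\alpha\cdot\mathbf p$ in the scalar case. For complex $p$, the pair $\pm\sqrt{p^2+1}$ stays within bounded distance of the pair $\pm p$. Hence $F\in\mathcal D$ if and only if both functions $p\mapsto F_j(p^2)$ lie in $\mathcal D$.

Let $Z$ be a homogeneous harmonic polynomial. If $F_j(p^2)\in\mathcal D$, then $F_j(\mathbf p^2)Z(\mathbf p)$ is the Fourier transform of a function in $C_c^\infty(B_R)$. This follows from the Paley–Wiener theorem and the inequality $|\operatorname{Im}\sqrt{\mathbf p\cdot\mathbf p}|\le|\operatorname{Im}\mathbf p|$ on $\mathbb C^d$.

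Conversely, for $g\in C_c^\infty(B_R)$ the function

$$p\longmapsto p^{-\deg Z}\int_{S^{d-1}}Z(\omega)^\dagger\,\hat g(p\omega)\,d\omega$$

is even and lies in $\mathcal D$. Indeed, $Z$ is orthogonal on the sphere to all polynomials of lower degree or of opposite parity. So every partial wave of smooth local data lies in $\mathcal D$. Taking closures proves (a).

(b) Let $\mathcal B'$ be the stated space of entire functions, with norm $\|F\|_c^2=\int_{\mathbb R}|F|^2(1+E^2)^c\,dE$. For $F\in\mathcal B'$ the function $(F(E)-F(0))/E$ lies in $L^2(\mathbb R)$. So, by the Paley–Wiener theorem, $\mathcal B'$ is the Fourier image of the space of distributions in the Sobolev space $H^c(\mathbb R)$ that are supported in $[-R,R]$.

Hence $\mathcal B'$ is complete, and its unit ball is uniformly bounded on compact subsets of $\mathbb C$. Dilation and mollification show that $\mathcal D$ is dense in it. Since $w$ is locally integrable, $\|F\|_{L^2(w)}\le C\|F\|_c$.

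Suppose the reverse inequality fails. Then there are $F_n$ with $\|F_n\|_c=1$ and $\|F_n\|_{L^2(w)}\to0$. By Montel's theorem a subsequence converges locally uniformly. The limit vanishes on $\Sigma$, so it is zero. Since $w\asymp(1+E^2)^c$ for $|E|\ge2$, we get $\|F_n\|_c\to0$ along the subsequence, a contradiction. So the two norms are equivalent and $\mathcal B'=\mathcal B$. ∎

## 6. Proof of Theorem 2

Fix a partial wave. Let $T$ be the compression to $\mathcal B$ of multiplication by $\operatorname{sgn}E$. It is a self-adjoint contraction. It has no eigenvalue $\pm1$, since an eigenvector would be a nonzero entire function vanishing on a half-line. So

$$T=-\tanh(\pi\Lambda)$$

for a unique self-adjoint operator $\Lambda$ on $\mathcal B$. Let $\mathsf E$ be its spectral measure.

We write $\Phi_\nu$ for the function $\varphi_1$ of Proposition 3. We write $\xi_z\in\mathcal B$ for the vector with $\langle\xi_z,F\rangle=F(z)$. Note that

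$$w_\nu=\cosh(\pi\nu)\,(\operatorname{sgn}E+\tanh\pi\nu)\,w.\tag{20}$$

### Step 1: orthogonality and a reproducing formula

Let $F\in\mathcal D$. By (B), $F\psi_j$ decays faster than any power in $\mathbb C\setminus\Sigma$, and its integrals over small circles around $\pm1$ tend to zero. Cauchy's formula gives

$$F(z)\psi_j(z)=\frac1\pi\int_\Sigma\frac{F\varphi_j\,w_\nu}{E-z}\,dE\qquad(z\notin\Sigma).\tag{21}$$

Replacing $F$ by $(E-z)F$ yields

$$\int_\Sigma F\,\Phi_\nu\,w_\nu\,dE=0.\tag{22}$$

Define the entire function

$$\kappa_z(E)=\frac{\varphi_2(z)\varphi_1(E)-\varphi_1(z)\varphi_2(E)}{\pi(E-z)} .$$

By (21) and $\psi_1\varphi_2-\psi_2\varphi_1=1$,

$$\int_\Sigma F\,\kappa_z\,w_\nu\,dE=F(z).\tag{23}$$

The $\varphi_j$ are polynomially bounded on $\mathbb R$ by (C). So (23) extends by continuity to all $z\in\mathbb C$.

### Step 2: completeness

Fix $z\in\mathbb R$ and put $\ell(\nu)=\Phi_\nu(z)/\Phi_\nu(1)$. By (A), $\ell$ is real and continuous.

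In $\kappa=\kappa_z-\ell(\nu)\kappa_1$, the coefficient of $\varphi_1(E)$ is $O(|E|^{-1})$. The coefficient of $\varphi_2(E)$ is

$$-\frac{\varphi_1(z)}\pi\Big(\frac1{E-z}-\frac1{E-1}\Big)=O(|E|^{-2}).$$

By (C), $\kappa^\pm=O(e^{-\theta})$. So $\kappa\in\mathcal B$, by (A) and Lemma 4. Equations (20) and (23) now say that

$$\xi_z-\ell(\nu)\xi_1=\cosh(\pi\nu)\,(\tanh\pi\nu-\tanh\pi\Lambda)\,\kappa .$$

Hence, for every $\nu$, with $I_\epsilon=[\nu-\epsilon,\nu+\epsilon]$,

$$\big\|\mathsf E(I_\epsilon)\big(\xi_z-\ell(\nu)\xi_1\big)\big\|^2=O(\epsilon^2).\tag{24}$$

For $x,x'\in\{1,z\}$ let $\mu_{xx'}=\langle\xi_x,\mathsf E(\cdot)\xi_{x'}\rangle$. Put $\mu=\mu_{11}+\mu_{zz}$ and $m_{xx'}=d\mu_{xx'}/d\mu$. By the differentiation theorem for measures, for $\mu$-almost every $\nu$ we have $\mu_{xx'}(I_\epsilon)/\mu(I_\epsilon)\to m_{xx'}(\nu)$, and $\epsilon/\mu(I_\epsilon)$ has a finite limit. Dividing (24) by $\mu(I_\epsilon)$ therefore gives

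$$m_{zz}-2\ell\operatorname{Re}m_{z1}+\ell^2m_{11}=0\qquad\mu\text{-almost everywhere}.$$

Integration over a bounded interval $I$ gives $\|\mathsf E(I)\xi_z-\ell(\Lambda)\mathsf E(I)\xi_1\|^2=0$. Hence $\xi_z=\ell(\Lambda)\xi_1$.

The vectors $\xi_z$ with $z\in\mathbb R$ are total in $\mathcal B$. So $\xi_1$ is cyclic for $\Lambda$. Put $d\rho=\Phi_\nu(1)^{-2}d\mu_{11}$, a locally finite measure. The spectral theorem gives a unitary $\mathcal W:L^2(\rho)\to\mathcal B$ that turns multiplication by $\nu$ into $\Lambda$ and sends the function $\nu\mapsto\Phi_\nu(1)$ to $\xi_1$. It then sends $\nu\mapsto\Phi_\nu(z)$ to $\xi_z$. Therefore

$$(\mathcal Wg)(z)=\int g(\nu)\,\Phi_\nu(z)\,d\rho(\nu)\qquad(z\in\mathbb R).\tag{25}$$

### Step 3: wave packets

**Lemma 5.** *Let $\sigma$ be a compactly supported complex measure on $\mathbb R$, and put $F_\tau=\int e^{i\tau\nu}\Phi_\nu\,d\sigma(\nu)$.*

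*(a) If $\sup_{\tau\in\mathbb R}\|F_\tau\|_{L^2(w)}<\infty$, then $d\sigma=g\,d\nu$ with $g\in L^2(\mathbb R)$.*

*(b) If $d\sigma=g\,d\nu$ with $g\in L^2(\mathbb R)$, then $F_\tau\in\mathcal B$ and $\|F_\tau\|\le C\|g\|_2$. The constant depends only on an interval containing the support. Moreover,*

$$\lim_{\tau\to+\infty}\|F_\tau\|^2=\pi\int\cosh(\pi\nu)\,|g|^2\,d\nu .$$

**Proof.** Fix a sign, and put

$$S_1(x)=\int e^{ix\nu}e^{\mp\pi\nu/2+i\delta_\pm(\nu)}\,d\sigma,\qquad S_2(x)=\int e^{ix\nu}e^{\mp\pi\nu/2-i\delta_\pm(\nu)}\,d\sigma .$$

By (C),

$$2iF_\tau^\pm(\theta)=e^{iR\sinh\theta}S_1(\tau\pm\theta)-e^{-iR\sinh\theta}S_2(\tau\mp\theta)+\int e^{i\tau\nu}\,\mathcal R(\nu,\theta)\,d\sigma(\nu),\tag{26}$$

where $|\mathcal R(\nu,\theta)|\le Ce^{-\theta}$. The last term is bounded in $L^2(\mathbb R_+)$, uniformly in $\tau$.

(a) Take the upper sign. The $S_j$ and their derivatives are bounded, and $1/\cosh\theta$ is integrable. So one integration by parts bounds the cross term

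$$\int_0^{\theta_0}e^{2iR\sinh\theta}\,S_1(\tau+\theta)\,\overline{S_2(\tau-\theta)}\,d\theta$$

uniformly in $\theta_0$ and $\tau$. Hence $\int_{-\infty}^\tau|S_2|^2$ is bounded in $\tau$, so $S_2\in L^2(\mathbb R)$. Plancherel's theorem gives (a).

(b) The norm bound follows from (26) and Plancherel's theorem. Then $F_\tau\in\mathcal B$ by (A) and Lemma 4.

Let $\tau\to+\infty$. The last term of (26) tends to zero in $L^2(\mathbb R_+)$, by the Riemann–Lebesgue lemma and dominated convergence. The term with argument $\tau+\theta$ also tends to zero in $L^2(\mathbb R_+)$. The squared norm of the term with argument $\tau-\theta$ tends to $2\pi\int e^{\mp\pi\nu}|g|^2d\nu$. Divide by $4$ and add the two signs. ∎

### Step 4: the spectral measure

Let $I$ be a bounded Borel set and $\sigma=\rho|_I$. By (25), $F_\tau=\mathcal W(e^{i\tau\nu}1_I)$, so $\|F_\tau\|^2=\rho(I)$ for all $\tau$.

Lemma 5(a) shows that $d\rho=\varrho\,d\nu$ with $\varrho\in L^2_{\rm loc}$. Lemma 5(b) then gives

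$$\int_I\varrho\,d\nu=\pi\int_I\cosh(\pi\nu)\,\varrho^2\,d\nu .$$

So, almost everywhere, $\varrho$ equals either $0$ or $1/(\pi\cosh\pi\nu)$.

Suppose $\varrho=0$ on a bounded Borel set $Z$, so that $\mathsf E(Z)=0$. By Lemma 5(b), the formula $\mathcal Zg=\int_Zg\,\Phi_\nu\,d\nu$ defines a bounded operator $L^2(Z,d\nu)\to\mathcal B$. By (20), (22) and Fubini's theorem,

$$T\mathcal Zg=\mathcal Z\big(-\tanh(\pi\nu)\,g\big).$$

A bounded intertwiner of self-adjoint operators intertwines their spectral projections. So $\mathcal Z=\mathsf E(Z)\mathcal Z=0$. The limit formula of Lemma 5(b), with $g=1_Z$, now forces $Z$ to be Lebesgue null. We conclude that

$$d\rho=\frac{d\nu}{\pi\cosh\pi\nu}.\tag{27}$$

### Step 5: proof of (i) and (ii)

For $g\in L^2(\rho)$ put $F=\mathcal Wg$ and

$$g_\pm=\frac{e^{\mp\pi\nu/2}}{\sqrt{2\pi}\,\cosh\pi\nu}\;g .$$

The map $g\mapsto(g_+,g_-)$ is a bijection from $L^2(\rho)$ onto the set of pairs in $L^2(\mathbb R)\oplus L^2(\mathbb R)$ with $g_-=e^{\pi\nu}g_+$.

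If $g$ has compact support, then (25), (27) and (C) give $F^\pm=\mathcal V_\pm g_\pm$. Moreover,

$$\|F^\pm\|^2=\Big\langle F,\frac{1\pm T}2F\Big\rangle=\int\frac{e^{\mp\pi\nu}}{2\cosh\pi\nu}\,|g|^2\,d\rho=\|g_\pm\|_2^2 .$$

So $\mathcal V_\pm$ extend to isometries, and $F^\pm=\mathcal V_\pm g_\pm$ for all $g\in L^2(\rho)$.

The range of $\mathcal V_\pm$ contains $\{F^\pm:F\in\mathcal D\}$. This set is dense, by the usual Reeh–Schlieder argument. Indeed, let $F_0\in L^2(w)$ be supported on one half-line and orthogonal to $\mathcal D$. The Fourier transform of the tempered distribution $\overline{F_0}\,w$ is the boundary value of a function holomorphic in a half-plane, and it vanishes on $(-R,R)$. Hence $F_0=0$.

This proves (i). Together with Lemma 4(a), it also proves (ii).

### Step 6: proof of (iii)

For the Dirac field and $F_1,F_2\in\mathcal K_R$,

$$F_1\pm\imath F_2=P_+(F_1\pm iF_2)+P_-(F_1\mp iF_2).$$

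So $s$ has domain $P_+\mathcal K_R\oplus P_-\mathcal K_R$, and it interchanges $P_+F$ and $P_-F$ for each $F\in\mathcal K_R$. By (ii),

$$s(g_+,g_-)=(e^{-\pi\nu}g_-,\;e^{\pi\nu}g_+)=\Theta\,(e^{\pi\nu}g_+,\;e^{-\pi\nu}g_-)$$

on the maximal domain.

For a neutral field, $s$ has domain $P_+\mathcal K_R$, and $sP_+F=P_+\Gamma F=\Gamma P_-F$ for $F\in\mathcal K_R$. By (ii), $s=\Gamma\Theta\,e^{\pi\nu}$ on the maximal domain.

In both cases $s$ is an antiunitary of the one-particle space times a positive, injective, self-adjoint operator. Uniqueness of the polar decomposition gives (iii). ∎

## 7. An application and three checks

The relative entropy computation of [1] now extends to all masses.

**Corollary 6.** *Let $F=\Gamma F$ be smooth Majorana Cauchy data compactly supported in $B_R$, with partial waves $F_Y$. Let $\Psi=P_+F$ have norm one. On the field algebra of the double cone, the relative entropy of the one-particle state $\omega_\Psi$ with respect to the vacuum $\omega$ is*

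$$S(\omega_\Psi\|\omega)=-4\sum_Y\int_{\mathbb R}\nu\,\Big|\int_0^\infty v^+_\nu(\theta)\,F_Y^+(\theta)\,d\theta\Big|^2d\nu ,$$

*where $v_\nu^+$ is formed with the parameters $(a,b)$ of $Y$.*

**Proof.** The field operator $B=a(\Psi)+a(\Psi)^*$ is a self-adjoint unitary in the local algebra, and it maps the vacuum to $\Psi$. As in [1, §4], the relative modular operator is the conjugate by $B$ of the vacuum modular operator. So $S(\omega_\Psi\|\omega)=-\langle\Psi,\log\Delta\,\Psi\rangle$. This is well defined in $[0,\infty]$, because $\Psi$ lies in the domain of $\Delta^{1/2}$. Now apply Theorem 2. ∎

The following consistency checks concern $a,b>0$ and are not used in the proofs.

1. **Small mass.** Restoring $m$, the potential is $m^2U(mr,E/m)$. By (3), as $m\to0$ it tends to the Coulomb potential $-E^2-2\nu E/r+(c^2-\frac14)/r^2$. In a massless partial wave, the operator (1) acts as $-i\pi\big(E+E\partial_E^2+(2c+1)\partial_E\big)$. If $u(Er)$ is the regular Coulomb solution, then $E^{-c-1/2}u(E)$ is a generalized eigenfunction of this operator with eigenvalue $2\pi i\nu$. This agrees with Theorem 2, including the sign.

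2. **Large mass.** For fixed $\nu$ and $\theta$, (12) gives $v_\nu^\pm=\sin(R\sinh\theta+\gamma_\pm)+O(1/R)$. The functions $e^{i(R\sinh\theta+\nu\theta)}$ are eigenfunctions of a boost centred at distance $R$ from the origin. This is what the Bisognano–Wichmann theorem suggests.

3. **The scalar zero mode.** For $a=b$ and $\nu=0$, Proposition 1 gives $y=0$. Then $v_0^\pm=\sqrt{\pi Rp/2}\,J_a(Rp)$, where $p=\sinh\theta$ and $J_a$ is the Bessel function. Up to normalization, this is the wave function of the field smeared with $Y$ over the boundary sphere.
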